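\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\pr}{pr}
\renewcommand{\phi}{\varphi}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Ucal}{\mathcal{U}}
\newcommand{\Fbb}{\mathbb{F}}
\newcommand{\Pbb}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Mfrak}{\mathfrak{M}}
\newcommand{\nil}{{\rm nil}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}

\begin{document}

\title{Connected components of symplectic Kisin varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

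\begin{abstract}
We determine the connected components of the varieties of self-dual finite flat models of a symplectic Galois representation. The dimension, the $p$-adic field, the representation and the minuscule Hodge type are arbitrary. For $p>2$ it follows that two symplectic Barsotti--Tate lifts lie on the same component of the deformation space as soon as their unramified parts have the same reduction. In particular the flat deformation ring of an absolutely irreducible representation into $\GSp_{2g}$, with fixed Hodge type, is a domain or zero. The number of components is bounded in terms of $g$, whereas for $\GL_4$ we show that it is unbounded.
\end{abstract}
\maketitle

\section{Introduction}

The patching method proves automorphy one component of a local deformation space at a time. To find the components of a flat deformation ring, Kisin \cite{Kisin} resolved it by a moduli space of finite flat group schemes. This turned the problem into that of finding the connected components of a projective variety over a finite field, now called a \emph{Kisin variety} \cite{PR}. He also proposed an answer \cite[2.4.16]{Kisin}, according to which the variety is connected if the residual representation is absolutely irreducible.

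For $\GL_2$ this was proved in increasing generality by Kisin, Gee \cite{Gee}, Imai \cite{Imai} and Hellmann \cite{Hellmann}, the last of whom treats absolutely irreducible representations and all cocharacters. If the ramification index is less than $p-1$, there is at most one finite flat model \cite{Raynaud}. For absolutely irreducible representations into $\GL_n$, Chen and Nie \cite{CN} proved connectedness for cocharacters of the shape $(a,b,\dots,b)$, and for $n=3$ over a totally ramified field. They also showed that the conjecture is false in general. Kisin's resolution has recently been extended to $\GL_3$ in weight $(2,1,0)$ in \cite{BLL}.

The group attached to polarized abelian varieties is $\GSp_{2g}$. The resolution was constructed for it by Broshi \cite{Broshi}, and for general reductive groups by Levin \cite{Levin}, who also proves that the deformation ring is formally smooth over an unramified field if $p>3$. To our knowledge the components over ramified fields had not been determined for any $g\geq2$. We show that the picture known for $\GL_2=\GSp_2$ persists for all symplectic groups.

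To state the results, let $p>2$ and let $K/\Q_p$ be a finite extension with residue field $k$, residue degree $f$, ramification index $e$ and inertia group $I_K\subset G_K$. Fix a continuous representation $\bar\rho:G_K\to\GSp_{2g}(\Fbb)$ over a finite field of characteristic $p$, and a set $\Sigma$ of embeddings $K\hookrightarrow\bar\Q_p$. A \emph{lift of type $\Sigma$} is a crystalline lift $\rho:G_K\to\GSp_{2g}(\bar\Z_p)$ whose Hodge--Tate weights are $0$ and $1$, each $g$ times, at the embeddings in $\Sigma$, and are all $0$ at the other embeddings. Here the cyclotomic character has weight $-1$. Up to a twist these are all the minuscule Hodge types, and $H^1$ of an abelian variety with good reduction corresponds to the set of all embeddings.

Let $R^\Sigma$ be the framed deformation ring of these lifts. By a \emph{component} we mean an irreducible component of $\Spec R^\Sigma[1/p]$, the coefficient field being sufficiently large. For a lift $\rho$ let
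\[U(\rho)\subset\bar\Fbb_p^{2g}\]
be the reduction of the direct summand $\rho^{I_K}$ of $\bar\Z_p^{2g}$. For an abelian variety its dimension is the $p$-rank of the special fiber.

\begin{theo}\label{mainA}
Two lifts $\rho,\rho'$ of type $\Sigma$ with $U(\rho)=U(\rho')$ lie on the same component. In particular, all lifts without nonzero inertia invariants lie on a single component. If $\bar\rho^{I_K}=0$, for instance if $\bar\rho$ is absolutely irreducible, then $R^\Sigma$ is a domain or zero.
\end{theo}

\begin{theo}\label{mainB}
The subspaces $U(\rho)$ are the points of a closed subvariety $\Ucal$ of the Grassmannian of $\bar\rho^{I_K}$, given by the explicit conditions of Theorem \ref{theoX}(ii). The map $\rho\mapsto U(\rho)$ induces a bijection from the set of components onto $\pi_0(\Ucal)$. The number of components is bounded in terms of $g$ alone.
\end{theo}

In many cases a polynomial already separates the components. Let $P_\rho\in\bar\Z_p[t]$ be the characteristic polynomial of $\phi^f$ on $D_{\rm cris}(\rho)$.

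\begin{cor}\label{mainC}
Assume that $g\leq2$, or that the eigenspaces of Frobenius on $\bar\rho^{I_K}\otimes\bar\Fbb_p$ have dimension at most one. Then two lifts $\rho,\rho'$ of type $\Sigma$ lie on the same component if and only if $P_\rho$ and $P_{\rho'}$ have the same image in $\bar\Fbb_p[t]$.
\end{cor}

For example, take two principally polarized abelian surfaces over $K$ with good reduction, and a symplectic isomorphism between their $p$-torsion. They give points of the same component exactly when their Weil polynomials are congruent modulo $p$.

The polarization is essential. Without it, not even the boundedness in Theorem \ref{mainB} survives.

\begin{theo}\label{mainD}
Let $p\geq5$ and $e\geq4p+4$. There are a representation $G_K\to\GL_4(\Fbb)$ and a Hodge type with weights in $\{0,1\}$ whose framed crystalline deformation ring has at least
\[\big(2\lfloor e/(4p+4)\rfloor+1\big)^f\]
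components, although none of the lifts has nonzero inertia invariants.
\end{theo}

The proof of Theorem \ref{mainA} needs no classification of $\phi$-modules. We view finite flat models as modules over an algebra with involution, generated by $u$, the Frobenius and its adjoint. This algebra has a triangular decomposition. The construction of Shapovalov \cite{Shapovalov} therefore puts a \emph{symmetric} form on each simple module $S$ occurring between two self-dual models with the same unit root part. Because of this sign, $S\oplus S^*$ contains a projective line of Lagrangian submodules, and along this line one model moves closer to the other. Joining models by projective lines goes back to \cite{Kisin}. Our lines are also analogous to the families of polarized $p$-divisible groups obtained by varying a subgroup $\alpha_p$; see \cite{Viehmann} for the components of the corresponding Rapoport--Zink spaces.

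\section{Notations}

In Sections 2--4 the prime $p$ is arbitrary and $F=\bar\Fbb_p$. Let $\phi$ be the continuous $F$-linear endomorphism of $F((u))$ with $\phi(u)=u^p$, and let $v$ be the $u$-adic valuation. The index $j$ runs through $\Z/f\Z$.

Let $r=(r_j)$ be a tuple of nonnegative integers. A \emph{polarized $\phi$-module of type $r$} is a sum $N=\bigoplus_jN_j$ of $2g$-dimensional symplectic spaces over $F((u))$, with $\phi$-linear maps $\Phi:N_{j-1}\to N_j$ such that
\begin{equation}\label{pol}
\langle\Phi x,\Phi y\rangle=c_ju^{r_j}\phi(\langle x,y\rangle)\qquad(x,y\in N_{j-1})
\end{equation}
for some $c_j\in F^\times$. The linearization of $\Phi$ is then bijective. A \emph{lattice} is a sum $L=\bigoplus L_j$ of $F[[u]]$-lattices $L_j\subset N_j$, and $L^\perp$ denotes the dual lattice. We study
\[X=\{L\subset N\ \text{a lattice}\mid \Phi(L)\subset L,\ L=L^\perp\}.\]

Let us compare this with the definition in \cite{PR}. Over $F$ the group $\Res_{k/\Fbb_p}\GSp_{2g}$ is a product of $f$ copies of $\GSp_{2g}$, which Frobenius permutes cyclically. Let $\gamma_j\in\GSp_{2g}(F((u)))$, and let $\nu_j$ be dominant cocharacters. The Kisin variety $C_\nu(\gamma)$ is the reduced subscheme of the affine Grassmannian formed by the classes of those $(h_j)$ for which $h_j^{-1}\gamma_j\phi(h_{j-1})$ has elementary divisors $\leq\nu_j$ for all $j$.

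\begin{prop}\label{compare}
Suppose that $\nu_j$ has the weights $m_j+r_j$ and $m_j$, each $g$ times. Then $C_\nu(\gamma)$ is empty, or it is identified with $X$ for a polarized $\phi$-module of type $r$.
\end{prop}
\begin{proof}
Put $N_j=F((u))^{2g}$ and $\Phi=u^{-m_j}\gamma_j\phi$ on $N_{j-1}$. A point of the affine Grassmannian is a lattice with $L_j=u^{s_j}L_j^\perp$ for some $s_j\in\Z$. A dominant cocharacter is $\leq\nu_j$ if and only if it has the same similitude as $\nu_j$ and all its weights are $\geq m_j$. The second condition says that $\Phi(L)\subset L$. The first prescribes all the numbers $ps_{j-1}-s_j$, and hence all $s_j$. If $C_\nu(\gamma)\neq\emptyset$, we may therefore rescale the forms so that $s_j=0$. Then (\ref{pol}) holds with units $c_j\in F[[u]]^\times$. To make them constant, multiply the forms by the units $z_j\in1+uF[[u]]$ solving $z_j=c_j(0)c_j^{-1}\phi(z_{j-1})$; these are given by a convergent infinite product.
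\end{proof}

Until the end of Section 4 we fix $N$ and assume $X\neq\emptyset$. Put
\[(x,y)=\sum_j\ \text{coefficient of $u^{-1}$ in}\ \langle x_j,y_j\rangle.\]
This is an alternating $F$-bilinear form, and $L^\perp$ is the annihilator of $L$ under it. It identifies $N$ with the space of linear forms $N\to F$ that vanish on some lattice. Hence every continuous $F$-linear endomorphism $a$ of $N$ has an adjoint $a^*$, defined by $(ax,y)=(x,a^*y)$, and $a^{**}=a$. Multiplication by $u$ and the projectors $\epsilon_j:N\to N_j$ are self-adjoint. We set
\[\Psi=\Phi^*:N_j\longrightarrow N_{j-1}.\]
Up to a power of $u$ and a constant, this is Fontaine's operator $\psi$.

Let $\Acal$ be the $F$-algebra of endomorphisms of $N$ generated by $u$, $\Phi$, $\Psi$ and the $\epsilon_j$. It is stable under $*$. A \emph{model} is an $\Acal$-stable lattice, that is, a lattice $H$ such that $H$ and $H^\perp$ are $\Phi$-stable. Sums, intersections and duals of models are models (compare \cite{Raynaud}), and $X$ is the set of self-dual models.

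\section{Some lemmas on models}

\begin{lem}\label{words}
The algebra $\Acal$ is spanned over $F$ by the elements
\begin{equation}\label{word}
u^a\,\Phi^m\,\epsilon_j\,\Psi^n\,u^b\qquad(a,b,m,n\geq0).
\end{equation}
The involution $*$ permutes them, exchanging $(a,m)$ with $(b,n)$.
\end{lem}
\begin{proof}
We have $\Phi u=u^p\Phi$, and by adjunction $u\Psi=\Psi u^p$. Let $i\geq0$ and $x,y\in N_{j-1}$. By (\ref{pol}), the number $(x,\Psi u^i\Phi y)=(\Phi x,u^i\Phi y)$ is the coefficient of $u^{-1}$ in $c_ju^{r_j+i}\phi(\langle x,y\rangle)$. So on $N_{j-1}$ we have
\begin{equation}\label{psiphi}
\Psi u^i\Phi=\begin{cases}c_ju^{l-1}&\text{if}\ r_j+i+1=pl\ \text{for an integer}\ l\ (\text{necessarily}\ l\geq1),\\ 0&\text{otherwise.}\end{cases}
\end{equation}
The span of the elements (\ref{word}) contains $1$, and it is stable under left multiplication by $u$, $\Phi$ and the $\epsilon_i$. It is also stable under left multiplication by $\Psi$. For $m\geq1$ this follows from (\ref{psiphi}), and for $m=0$ we have $\Psi u^a\epsilon_j\Psi^nu^b=\epsilon_{j-1}\Psi^{n+1}u^{ap^n+b}$.
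\end{proof}

\begin{lem}\label{unitroot}
{\rm (i)} There is a largest model $\Lambda$, and $\Lambda^\perp$ is the smallest one.

\noindent{\rm (ii)} Every model has a decomposition $H=U(H)\oplus H^\nil$ into $\Phi$-stable graded $F$-subspaces. Here $U(H)$ is finite-dimensional, $\Phi$ is bijective on it, and
\[H^\nil=\{x\in H\mid\Phi^nx\to0\}\supset uH.\]

\noindent{\rm (iii)} Let $W=U(\Lambda)$, and let $\pr:\Lambda\to W$ be the projection along $\Lambda^\nil$. Then $U(H)=H\cap W=\pr(H)$ for every model $H$. In particular $U$ commutes with sums and intersections of models.

\noindent{\rm (iv)} If $V\subset W$ is graded and $\Phi$-stable and $H$ is a model, then $H+F[u]V$ is a model and $U(H+F[u]V)=U(H)+V$.
\end{lem}
\begin{proof}
(i) Extend $v$ to $N$ using a basis. As the linearization of $\Phi$ is invertible, there is a constant $C$ with $v(\Phi x)\leq pv(x)+C$. If $v(x)<-C/(p-1)$, then $v(\Phi^nx)\to-\infty$. So all models lie in one lattice, and their sum is a model.

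(ii) Take the Fitting decomposition of the $F$-linear map $\Phi$ on $H/u^nH$. It is graded, since it is also that of $\Phi^f$. As $\Phi$ is nilpotent on $uH/u^nH$, the bijective parts for different $n\geq 1$ map isomorphically to each other. Now pass to the limit over $n$.

(iii) A finite-dimensional $\Phi$-stable subspace of $H^\nil$ is zero, because it is discrete and $\Phi$ is injective. So every finite-dimensional $\Phi$-stable subspace of $H$ lies in $U(H)$. Applied to $H$ and to $\Lambda$, this gives $U(H)=H\cap W$. Since $H^\nil\subset\Lambda^\nil$, we also get $\pr(H)=U(H)$.

(iv) We have $V=\Phi V$, so $F[u]V$ is $\Psi$-stable by (\ref{psiphi}). The formula follows from (iii), since $\pr$ kills $u\Lambda$.
\end{proof}

We call $U(H)$ the \emph{unit root part} of $H$. It injects into $H/uH$, so an $F$-basis of $W_j$ is linearly independent over $F((u))$. By (i), the set $X$ is closed in the Grassmannian of $\Lambda/\Lambda^\perp$; we regard it as a reduced projective $F$-scheme.

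A bilinear form $B$ on an $\Acal$-module is \emph{invariant} if $B(ax,y)=B(x,a^*y)$ for all $a\in\Acal$. The next lemma is the main point of the paper.

\begin{lem}\label{sign}
Let $H\subset H'$ be models such that $S=H'/H$ is a simple $\Acal$-module. Assume that $U(H)=U(H')$ and $U(H^\perp)=U(H'^\perp)$.

\noindent{\rm (i)} There is a nondegenerate invariant symmetric form on $S$.

\noindent{\rm (ii)} Every invariant alternating form on $S$ is zero.
\end{lem}
\begin{proof}
The first assumption gives $H'=H+H'^{\,\nil}$. So $\Phi$ is nilpotent on $S$, and hence on $S/uS\neq0$. Therefore there is a linear form $\lambda\neq0$ on $S$ with
\[\lambda(uS+\Phi S)=0.\]
The same argument applies to the dual module $H^\perp/H'^\perp$. It yields an element $y\neq0$ of $S$ with
\[uy=\Psi y=0,\]
which we may take homogeneous. As $S$ is simple, $S=\Acal y$. By Lemma \ref{words} it is spanned by the $u^a\Phi^my$. Hence
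\begin{equation}\label{top}
S=Fy+uS+\Phi S,
\end{equation}
and so $\lambda(y)\neq0$.

(i) Let $w$ be one of the elements (\ref{word}). Then $wy=0$ unless $b=n=0$, and $\lambda(wS)=0$ unless $a=m=0$. So $\lambda(wy)=0=\lambda(w^*y)$ unless $a=b=m=n=0$, in which case $w=w^*$. By linearity, $\lambda(cy)=\lambda(c^*y)$ for all $c\in\Acal$. For $c,d\in\Acal$ put
\[B(cy,dy)=\lambda(c^*dy)=\lambda(d^*cy).\]
The first expression depends on $d$ only through $dy$, and the second on $c$ only through $cy$. So $B$ is a well defined symmetric form on $S$, and it is clearly invariant. Its radical is a submodule, and $B(y,y)\neq0$. Hence $B$ is nondegenerate.

(ii) Let $B'$ be invariant and alternating. The linear form $B'(-,y)$ kills $uS$, $\Phi S$ and $y$, so it is zero by (\ref{top}). The radical of $B'$ is thus a nonzero submodule of $S$.
\end{proof}

If all $r_j\geq p$, then $S$ is one-dimensional. For small $r_j$ it can be much larger and can meet many of the $N_j$. The lemma takes the place of the step-by-step construction through the $N_j$ that is carried out for $g=1$ in \cite{Hellmann}.

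\begin{prop}\label{line}
Let $L\neq L'$ be points of $X$ with $U(L)=U(L')$. There is a morphism $\Pbb^1\to X$, $(s:t)\mapsto L_{s:t}$, such that $U(L_{s:t})=U(L)$ for all $(s:t)$, and
\[L_{1:0}=L,\qquad L_{0:1}\cap L'\supsetneq L\cap L'.\]
\end{prop}
\begin{proof}
Put $P=L\cap L'$, so that $P^\perp=L+L'$. By Lemma \ref{unitroot}(iii), every model between $P$ and $P^\perp$ has unit root part $U(L)$. The set of these models is stable under duality. Choose a model $P'$ with $P\subsetneq P'\subset L'$ such that $S=P'/P$ is simple. Lemma \ref{sign}(i) gives a nondegenerate invariant symmetric form $B$ on $S$.

Define $\beta:L\to S$ by $B(\beta x,y)=(x,y)$ for all $y\in S$. This map is $\Acal$-linear, and it is surjective because $P'\cap L^\perp=P$. Its kernel is the model $H=L\cap P'^\perp$, which contains $P$, and $H^\perp=L+P'$. Since $L\cap P'=P$, we obtain an isomorphism of $\Acal$-modules
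\[H^\perp/H=L/H\oplus P'/P\cong S\oplus S.\]
Both $L$ and $P'$ are isotropic for $(-,-)$. So the induced form on $S\oplus S$ is
\[\big((x,y),(x',y')\big)\longmapsto B(x,y')-B(x',y).\]
As $B$ is symmetric, the submodule $\{(sx,tx)\mid x\in S\}$ is Lagrangian for every $(s:t)\in\Pbb^1$. Its preimage $L_{s:t}\subset H^\perp$ is therefore a self-dual model, and it lies between $P$ and $P^\perp$. Finally $L_{1:0}=L$ and $L_{0:1}=H+P'\supset P'$.
\end{proof}

\section{The connected components}

Put $U_{\min}=U(\Lambda^\perp)\subset W$. If $\lambda$ is a linear form on $W/U_{\min}$, then $\lambda\circ\pr$ vanishes on $\Lambda^\perp$. So there is a unique $y_\lambda\in\Lambda/\Lambda^\perp$ with
\[(x,y_\lambda)=\lambda(\pr x)\qquad(x\in\Lambda).\]
We obtain an alternating form $\theta(\lambda,\lambda')=(y_\lambda,y_{\lambda'})$ on $(W/U_{\min})^*$, for which the graded pieces are orthogonal to each other.

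A graded $\Phi$-stable subspace $V\subset W$ is determined by its piece $V_0$, which can be any subspace of $W_0$ stable under $T=\Phi^f$. We thus view such $V$ as points of the Grassmannian ${\rm Gr}(W_0)$ of all subspaces of $W_0$. Recall that $\dim W_0\leq2g$.

\begin{theo}\label{theoX}
The map $L\mapsto U(L)$ is a morphism $X\to{\rm Gr}(W_0)$.

\noindent{\rm (i)} Any two points of a fiber are joined by a chain of rational curves in that fiber.

\noindent{\rm (ii)} The image $\Ucal$ consists of the graded $\Phi$-stable subspaces $V\subset W$ such that
\[V\supset U_{\min},\qquad\langle V_j,V_j\rangle\subset F[[u]]\ \ \text{for all}\ j,\qquad\theta\ \text{vanishes on}\ (W/V)^*.\]

\noindent{\rm (iii)} The map $\pi_0(X)\to\pi_0(\Ucal)$ is bijective, and these sets have at most $2^{4^g}$ elements.
\end{theo}
\begin{proof}
Let $P_L$ be the characteristic polynomial of $\Phi^f$ on $L_0/uL_0$. Its coefficients are regular functions on the reduced projective scheme $X$, so $P_L$ is locally constant. Up to a power of the variable, $P_L$ is the characteristic polynomial of the automorphism $T$ of $U(L)_0$. Hence the dimension of $U(L)_0=L\cap W_0$ is locally constant, and $L\mapsto L\cap W_0$ is a morphism.

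(i) This follows from Proposition \ref{line} by induction on $\dim L'/(L\cap L')$.

(ii) Let $V$ be graded and $\Phi$-stable with $U_{\min}\subset V\subset W$, and put
\[Y=\{y_\lambda\mid\lambda\in(W/V)^*\}\subset\Lambda/\Lambda^\perp.\]
The map $\pr$ kills $u\Lambda$ and commutes with $\Phi$ and the $\epsilon_j$. So $Y$ is killed by $u$, and is stable under $\Psi$ and the $\epsilon_j$. For $y,y'\in Y$ it follows that
\[(u^a\Phi^m\epsilon_j\Psi^nu^by,\,y')=(\epsilon_j\Psi^nu^by,\,\Psi^mu^ay')\]
is the pairing of two elements of $Y$. By Lemma \ref{words}, the module $\Acal Y$ is thus isotropic if and only if $Y$ is. Let $Q\subset\Lambda$ be the preimage of $\Acal Y$. It is a model, and we have shown that
\begin{equation}\label{Q1}
Q\subset Q^\perp\iff\theta\ \text{vanishes on}\ (W/V)^*.
\end{equation}
By the definition of the $y_\lambda$, every model $H$ satisfies
\begin{equation}\label{Q2}
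U(H)\subset V\iff(H,Y)=0\iff H\subset Q^\perp.
\end{equation}

Suppose that $V=U(L)$ with $L\in X$. The first two conditions hold because $\Lambda^\perp\subset L$ and $V\subset L=L^\perp$. By (\ref{Q2}) we have $L\subset Q^\perp$, so $Q\subset L\subset Q^\perp$. This gives the third condition.

Conversely, let $V$ satisfy the three conditions. The model $\Lambda^\perp+F[u]V$ has unit root part $V$, so it lies in $Q^\perp$ by (\ref{Q2}). Together with (\ref{Q1}) and the second condition, this shows that the model $P=Q+F[u]V$ satisfies $P\subset P^\perp\subset Q^\perp$. By (\ref{Q2}), every model between $P$ and $P^\perp$ has unit root part $V$. Let $L$ be maximal among the models with $P\subset L\subset L^\perp$. If $L\neq L^\perp$, choose a simple submodule $H'/L$ of $L^\perp/L$. The form $(-,-)$ vanishes on it by Lemma \ref{sign}(ii). Thus $H'\subset H'^\perp$, contrary to maximality. Hence $L\in X$ and $U(L)=V$.

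(iii) The map $X\to\Ucal$ is proper and surjective with connected fibers, which gives the bijection. Now let $z\in\Pbb(\bigwedge^dW_0)$ be the Pl\"ucker point of $V_0$. The Pl\"ucker relations are quadratic in $z$, and so is the condition that $\bigwedge^dT$ fixes $z$. The conditions in (ii) say that $V_0$ contains a given subspace, and that given alternating forms vanish on $V_0$ or on its annihilator. These are linear in $z$. By B\'ezout's inequality, a subset of $\Pbb^m$ defined by equations of degree $\leq2$ has at most $2^m$ irreducible components. Summing over $d$ gives the bound.
\end{proof}

\begin{cor}\label{charpoly}
Points $L,L'$ in one connected component of $X$ satisfy $P_L=P_{L'}$. The converse holds in each of the following cases:

\noindent{\rm (a)} $\dim U(L)_0\in\{0,1,g\}$;

\noindent{\rm (b)} $g\leq2$.
\end{cor}
\begin{proof}
We have seen the first assertion. If $r=0$, then $\Phi$ is bijective on $L/uL$ for all $L\in X$, so $L=F[[u]]W$ and $X$ is a point. Let $r\neq0$. We have $U(L)\subset\Phi^n(L)$ for all $n$, so (\ref{pol}) shows that $\langle-,-\rangle$ vanishes on $U(L)_j$. In particular $d=\dim U(L)_0\leq g$, and (b) follows from (a).

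For (a) let $\Ucal'\subset\Ucal$ be the locus where $T$ has the same characteristic polynomial on $V_0$ as on $U(L)_0$. By Theorem \ref{theoX}(iii) it suffices to show that $\Ucal'$ is connected. For $d=0$ it is a point.

Let $d=1$. If $U_{\min}\neq0$, then $\Ucal'$ is a point. Otherwise write $V_0=Fw$, and let $\theta_j\in\bigwedge^2W_j$ be the graded pieces of $\theta$. The conditions are that $w$ lies in a given eigenspace of $T$ and that $\theta_j\wedge\Phi^jw=0$ for $0\leq j<f$. So $\Ucal'$ is a projective space.

Let $d=g$. We claim that every graded $\Phi$-stable $V\subset W$ with $V_0$ isotropic of dimension $g$ lies in $\Ucal$. Put $V^\sharp=\{x\in N\mid(x,F[u]V)=0\}$, which contains $F[u]V$. By Lemma \ref{unitroot}(iv),
\[M=(L+F[u]V)^\perp+F[u]V=(L\cap V^\sharp)+F[u]V\]
is a model. Its dual $(L+F[u]V)\cap V^\sharp$ equals $M$. As $V\subset U(M)$ and $\dim U(M)_0\leq g$, the claim follows.

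Let $J\subset F((u))$ be the $F$-span of $\langle W_0,W_0\rangle$. By (\ref{pol}) we have $J=u^c\phi^f(J)$ for some $c$. The set $v(J\setminus\{0\})$ has $\dim J$ elements and is stable under $n\mapsto p^fn+c$, so $\dim J\leq1$. Thus on $W_0$ the form $\langle-,-\rangle$ is a multiple of an $F$-valued alternating form $\omega$, and $T$ is a similitude of $\omega$. An isotropic subspace of dimension $g$ is maximal. So $\Ucal'$ is the variety of $T$-stable Lagrangians in $W_0/{\rm rad}\,\omega$ with a given characteristic polynomial.

Let $T=T_sT_u$ be the Jordan decomposition. The $T_s$-stable Lagrangians with given eigenvalue multiplicities form a product of Grassmannians and Lagrangian Grassmannians. This is a flag variety of a product of general linear and symplectic groups, and $T_u$ acts through a unipotent element of that group. The fixed locus $\Ucal'$ is the image of a Springer fiber, hence is connected \cite[II.1]{Spaltenstein}.
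\end{proof}

\section{Application to deformation spaces}

Let $p>2$, and return to the notation of the introduction. Let $\Ocal$ be the ring of integers of a finite extension of $\Q_p$ containing all conjugates of $K$, with residue field $\Fbb$ (enlarged if necessary). We may assume that $\bar\rho$ has a lift of type $\Sigma$.

Fix a uniformizer $\pi$ of $K$ and a compatible system of $p$-power roots of $\pi$, and let $K_\infty$ be the field that they generate over $K$. We use Fontaine's covariant equivalence \cite{Fontaine} between representations of $G_{K_\infty}$ and \'etale $\phi$-modules. Index the embeddings of $k$ by $\Z/f\Z$ in such a way that Frobenius maps the factor $j-1$ of $k\otimes_{\Fbb_p}F$ to the factor $j$. Let $\Sigma_j\subset\Sigma$ consist of the embeddings that induce the $j$-th one on $k$, and put $r_j=\#\Sigma_j$. We use the following known results.

\begin{enumerate}
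\item[(K)] Lattices in crystalline representations with weights in $\{0,1\}$ are equivalent to finite free Kisin modules $\Mfrak$ of height $\leq1$, and are dual to Tate modules of $p$-divisible groups. The \'etale $\phi$-module of $\Mfrak$ is that of the restriction to $G_{K_\infty}$, and $D_{\rm cris}\cong(\Mfrak/u\Mfrak)[1/p]$. The weights at $\sigma$ are the elementary divisors of the Frobenius of $\Mfrak$ at $u=\sigma(\pi)$. The functor from Kisin modules to \'etale $\phi$-modules is fully faithful, and so is the restriction of crystalline representations to $G_{K_\infty}$. See \cite{KisinF}, in particular 2.1.12, 2.1.14 and 2.2.7.
\item[(B)] Restriction to $G_{K_\infty}$ is fully faithful on generic fibers of finite flat commutative $p$-group schemes over $\Ocal_K$ \cite[Theorem 3.4.3]{Breuil}.
\item[(L)] There is a projective $R^\Sigma$-scheme $\mathcal X$, defined as a flat closure in the space of symplectic Kisin lattices in the universal $\phi$-module, with $\mathcal X[1/p]=\Spec R^\Sigma[1/p]$. It is normal with reduced special fiber. Specialization gives a bijection $\pi_0(\Spec R^\Sigma[1/p])\to\pi_0(\mathcal X_0)$, where $\mathcal X_0$ is the fiber over the closed point of $\Spec R^\Sigma$. This is the main theorem of \cite{Levin} and its corollary, for $G=\GSp_{2g}$; see also \cite{Broshi}.
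\end{enumerate}

By flatness, the $F$-points of $\mathcal X_0$ are the reductions $L_\rho$ of the Kisin modules of the lifts $\rho$ of type $\Sigma$. These lie in the Kisin variety of the $\phi$-module of $\bar\rho$ for the cocharacter with weights $r_j$ and $0$. We identify this variety with $X$ by Proposition \ref{compare}.

\begin{prop}\label{bijection}
Every point of $X$ is of the form $L_\rho$. The map $\rho\mapsto L_\rho$ induces a bijection from the set of components onto $\pi_0(X)$.
\end{prop}
\begin{proof}
Let $L\in X$. After enlarging $\Ocal$ we may assume that $L$ and the forms are defined over $\Fbb$. Choose symplectic bases of the $L_j$. By the Cartan decomposition, the matrix of $\Phi:L_{j-1}\to L_j$ is
\[h\,\diag(u^{x_1},\dots,u^{x_g},u^{r_j-x_1},\dots,u^{r_j-x_g})\,h'\]
with $h,h'\in\GSp_{2g}(\Fbb[[u]])$ and $0\leq x_i\leq r_j$. Let $D=\prod_{\sigma\in\Sigma_j}(u-\sigma(\pi))$, and let $D_i$ be the product of any $x_i$ of its factors. Lift $h,h'$ to $\tilde h,\tilde h'\in\GSp_{2g}(\Ocal[[u]])$. As $j$ varies, the matrices
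\[\tilde h\,\diag(D_1,\dots,D_g,D/D_1,\dots,D/D_g)\,\tilde h'\]
define a Kisin module of height $\leq1$ that lifts $L$. It carries a perfect alternating pairing with values in a Kisin module of rank one and height $\leq1$.

By (K) we obtain a crystalline representation $\rho:G_K\to\GSp_{2g}(\Ocal)$ with the required weights. For a suitable basis, its reduction agrees with $\bar\rho$ on $G_{K_\infty}$. The duals of both come from finite flat group schemes, so by (B) they agree on $G_K$. Hence $\rho$ is a lift of type $\Sigma$ with $L_\rho=L$.

Thus $\mathcal X_0$ and $X$ have the same $F$-points. As $R^\Sigma[1/p]$ is normal, its connected components are irreducible. The second assertion now follows from (L), applied for all sufficiently large $\Ocal$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{mainA} and \ref{mainB} and of Corollary \ref{mainC}]
The $\phi$-submodule $F((u))W$ of $N$ corresponds to an unramified subrepresentation of $\bar\rho|_{G_{K_\infty}}\otimes F$. Its underlying space is identified with $W_0$, and under this identification $V_0$ is the subrepresentation attached to $F((u))V$. We claim that $U(L_\rho)_0$ becomes $U(\rho)$.

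Let $\Mfrak$ be the Kisin module of $\rho$. By \cite[1.2.11]{Kisin} it has a largest submodule $\Mfrak'$ whose linearized Frobenius is bijective. This submodule is a direct summand, and its formation commutes with reduction. So it reduces to $F[[u]]U(L_\rho)$. Kisin modules with bijective linearized Frobenius correspond to unramified representations of $G_{K_\infty}$, or equivalently of $G_K$. The two full faithfulness statements in (K) therefore show that $\Mfrak'$ corresponds to the largest unramified subrepresentation $\rho^{I_K}$ of $\rho$. This proves the claim.

Theorem \ref{mainB} and the first assertion of Theorem \ref{mainA} now follow from Theorem \ref{theoX} and Proposition \ref{bijection}. If $\bar\rho^{I_K}=0$, then $U(\rho)=0$ for all $\rho$. So $R^\Sigma[1/p]$ is normal with connected spectrum, and its subring $R^\Sigma$ is a domain. An absolutely irreducible $\bar\rho$ has no inertia invariants, since an absolutely irreducible unramified representation is a character.

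Finally, the reduction of $P_\rho$ is $P_{L_\rho}$ by (K). So Corollary \ref{charpoly} gives the necessity in Corollary \ref{mainC}, and the sufficiency for $g\leq2$. Under the other hypothesis, a Frobenius-stable subspace of $\bar\rho^{I_K}\otimes F$ is determined by its characteristic polynomial. The congruence then forces $U(\rho)=U(\rho')$, and Theorem \ref{mainA} applies.
\end{proof}

\section{The unpolarized case}

Let $p\geq5$ and $s\geq1$. Put $N_j=F((u))^4$, with basis $e_1,\dots,e_4$, and let $\gamma_j=u^s\delta$ for all $j$, where
\[\delta=\begin{pmatrix}u&1&0&0\\u^{2s}&0&0&0\\0&0&u^2&1\\0&0&u^{2s}&0\end{pmatrix}.\]
Let $\nu_j=(4s,2s,2s,0)$, and let $C_\nu(\gamma)$ be the Kisin variety for $\GL_4$, defined as in Section 2. For $a\in\Z$ let $L(a)$ be the lattice with basis $u^ae_1,u^ae_2,u^{-a}e_3,u^{-a}e_4$.

\begin{prop}\label{finite}
The variety $C_\nu(\gamma)$ is finite. Its points are the lattices $\bigoplus_jL(a_j)$ with $|pa_{j-1}-a_j|\leq s$ for all $j$. For each of them $\gamma\phi$ is nilpotent modulo $u$.
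\end{prop}
\begin{proof}
Let $L\in C_\nu(\gamma)$. We have $v(\det\gamma_j)=8s$, so the determinant condition forces $\bigwedge^4L_j$ to be the standard lattice. Hence $\bigwedge^2L_j$ is self-dual for the wedge product. The last two entries of $\nu_j$ have sum $2s$, so $\bigwedge^2(\delta\phi)$ maps $\bigwedge^2L_{j-1}$ into $\bigwedge^2L_j$.

Write $z_{ab}$ for the coordinates of $z\in\bigwedge^2N_j$. Let $m_j\geq0$ be minimal such that $z_{13},z_{14},z_{23},z_{24}$ have valuation $\geq-m_j$ for all $z\in\bigwedge^2L_j$. For $z\in\bigwedge^2L_{j-1}$, the coefficient of $e_1\wedge e_3$ in the image of $z$ is
\[u^3\phi(z_{13})+u^2\phi(z_{23})+u\phi(z_{14})+\phi(z_{24}).\]
The nonzero terms have distinct valuations modulo $p$, so each has valuation $\geq-m_j$. Therefore $pm_{j-1}\leq m_j+3$ for all $j$. As $p\geq5$, all $m_j$ vanish.

By self-duality, $\bigwedge^2L_j$ thus contains the unimodular lattice spanned by the $e_a\wedge e_b$ with $a\leq2<b$. This lattice splits off. Its complement is a self-dual lattice in a hyperbolic plane, so it has a basis $u^te_1\wedge e_2,\ u^{-t}e_3\wedge e_4$. The pairwise sums of the elementary divisors of $L_j$ are then $t,0,0,0,0,-t$, which forces $t=2a_j$ to be even. We get $\bigwedge^2L_j=\bigwedge^2L(a_j)$, and so $L_j=L(a_j)$.

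Conversely, let $L_j=L(a_j)$ and $b_j=pa_{j-1}-a_j$. The matrix of $\gamma_j\phi$ in the given bases arises from $\delta$ by multiplying its two blocks by $u^{s+b_j}$ and $u^{s-b_j}$. Its elementary divisors $s\pm b_j,\ 3s\pm b_j$ are $\leq\nu_j$ if and only if $|b_j|\leq s$. In that case the matrix is strictly upper triangular modulo $u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainD}]
Let $n=\lfloor e/(4p+4)\rfloor$ and $s=(p+1)n$, so that $4s\leq e$. The matrix $u^s\delta$ defines a Kisin module over $k[[u]]$ of height $\leq1$. By \cite[2.3.5]{KisinF} it comes from a finite flat group scheme, which gives $\bar\rho$.

Above each embedding of $k$, assign the weights $(1,0,0,0)$ to $2s$ embeddings of $K$, the weights $(1,1,1,0)$ to $2s$ others, and $(0,0,0,0)$ to the rest. Their sum is $\nu_j$. By \cite[Corollary 2.4.10]{Kisin}, the components of the framed deformation ring of this Hodge type correspond to the connected components of $C_\nu(\gamma)$. By Proposition \ref{finite}, each $(a_j)\in[-n,n]^f\cap\Z^f$ gives an isolated point, so there are at least $(2n+1)^f$ components. All points have zero unit root part, so by the argument of Section 5 no lift has nonzero inertia invariants.
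\end{proof}

\end{document}
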